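# A short proof of the planar Khavinson–Shapiro conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shao and Zhan recently proved that ellipses are the only bounded planar domains, bounded by finitely many disjoint Jordan curves, on which the Dirichlet problem with polynomial data always has a polynomial solution. We give a short, self-contained proof by comparing leading terms of polynomials. It also shows that three data, of degree at most three, suffice.

## 1. Introduction

On the boundary of an ellipsoid, every polynomial agrees with a harmonic polynomial. Khavinson and Shapiro [2] conjectured that no other bounded domain has this property. We prove the following form of the planar case. Circles count as ellipses.

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be a nonempty bounded open set whose boundary has no isolated points. Suppose that each of*
$$x^2+y^2,\qquad x(x^2+y^2),\qquad y(x^2+y^2)$$
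*agrees on $\partial\Omega$ with a harmonic polynomial. Then $\partial\Omega$ is an ellipse and $\Omega$ is its bounded interior.*

No bound is assumed on the degrees of the harmonic polynomials.

**Previous results.** Partial results are due to Chamberland and Siegel [1], Lundberg and Render [3], Render [5] and Tikaradze [7], among others. Render [4] reduced the conjecture to an algebraic conjecture stated in [1].

The best previous result in the plane, and the only complete proof we know of, is due to Shao and Zhan [6, Theorem 1.1]. They obtain the conclusion of Theorem 1 when $\partial\Omega$ is a finite union of disjoint Jordan curves and *every* polynomial agrees on it with a harmonic polynomial. Such a boundary has no isolated points, so Theorem 1 contains their theorem.

Their proof has two cases, according to the group generated by the ratios of the asymptotic slopes of the complexified boundary. One case is a descent in degree. The other uses Laurent roots on the branches at infinity, intersection multiplicities, Bézout's theorem, and a rank computation in a localized coordinate ring.

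**What is new.** We replace both cases by one observation. For data whose leading term is not harmonic on the asymptotic directions of the curve, the *gap* between the degree of the solution and the degree of the datum is always the same. Comparing a quadratic datum with a cubic one then finishes the proof. There is no case distinction, and no series, branches, intersection multiplicities or localization are needed.

The whole proof is in Sections 2 and 3. The sufficiency of three data is also new. Section 4, which is not needed for Theorem 1, removes the hypothesis on isolated points and proves Tikaradze's algebraic conjecture [7, Conjecture 1.2] in characteristic zero.

**Borrowed ideas.** The passage from the boundary to congruences modulo one polynomial follows Render [4]. The set of slopes, the cubic test monomials and the factorization of $A^\ell-B^\ell$ appear in [6, §§4–5], where the factorization is applied to the solution for the datum $x^2+y^2$. Here we apply it to arbitrary solutions and minimize the gap. No result of these papers is assumed.

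## 2. The degree bound

Put $z=x+iy$ and $w=x-iy$, so that $\mathbb C[x,y]=\mathbb C[z,w]$. Since $\Delta=4\partial_z\partial_w$, the harmonic polynomials are exactly those of the form $A(z)-B(w)$. We write $f_n$ for the homogeneous part of degree $n$ of $f$, and set $\deg 0=-\infty$.

**Theorem 2.** *Let $q\in\mathbb R[x,y]$ be nonzero. If each of $zw$, $z^2w$, $zw^2$ is congruent modulo $q$ in $\mathbb C[z,w]$ to a harmonic polynomial, then $\deg q\le2$.*

**Proof.** Suppose that $m=\deg q\ge3$. All congruences are modulo $q$.

*Slopes.* Let $zw\equiv h$ with $h$ harmonic. Then $h-zw$ is a nonzero multiple of $q$. Hence $d=\deg h\ge3$, and $q_m$ divides $h_d=\alpha z^d+\beta w^d$. The real form $q_m$ is not a constant multiple of $z^m$ or $w^m$, so $\alpha\beta\ne0$. Thus, up to a constant,
$$q_m=\prod_{s\in S}(w-sz),$$
where $S$ is a set of $m\ge3$ distinct nonzero numbers. Rescaling the variable $w$ preserves degrees, harmonicity and the hypothesis on the three monomials, so we may assume that $1\in S$. The reality of $q$ is not used again.

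*Leading terms.* For $\deg f\le n$, let $\sigma_n(f)$ be the function $s\mapsto f_n(1,s)$ on $S$. Then
$$f\equiv g\ \text{ and }\ \deg f,\deg g\le n\quad\Longrightarrow\quad\sigma_n(f)=\sigma_n(g),\tag{1}$$
because $q_m$ divides $(f-g)_n$. If $h$ is harmonic of degree at most $n$, then $\sigma_n(h)$ lies in the space of functions
$$W_n=\operatorname{span}\{1,s^n\}\subset\mathbb C^S.$$

Call a polynomial $f$ of degree $n\ge0$ *mixed* if $\sigma_n(f)\notin W_n$. A *relation* is a congruence $f\equiv h$ with $f$ mixed and $h$ harmonic. Its *gap* is $\deg h-\deg f$.

**Step 1.** *Let $f\equiv h$ be a relation, with $n=\deg f$ and $N=\deg h$. Then $N>n$, and $s^N=1$ on $S$. After dividing the relation by a constant, $h=A(z)-B(w)$ with $A$ and $B$ monic of degree $N$.*

If $N\le n$, then (1) gives $\sigma_n(f)=\sigma_n(h)\in W_n$, although $f$ is mixed. So $N>n$, and (1) gives $\sigma_N(h)=\sigma_N(f)=0$. Writing $h_N=\alpha z^N+\beta w^N$, we have $\alpha+\beta s^N=0$ on $S$. Taking $s=1$ gives $\alpha=-\beta\ne0$, and the assertions follow.

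**Step 2.** *In the notation of Step 1, for every $\ell\ge1$ there is a relation with harmonic side $A^\ell-B^\ell$ and the same gap $N-n$.*

Multiply $f\equiv A-B$ by $C=\sum_{j=0}^{\ell-1}A^jB^{\ell-1-j}$ to get
$$fC\equiv A^\ell-B^\ell.$$
Put $k=(\ell-1)N$. Since $\sigma_N(A)=1$ and $\sigma_N(B)=s^N=1$, we have $\sigma_k(C)=\ell$ and $\deg C=k$. Since also $s^k=1$ on $S$,
$$\sigma_{n+k}(fC)=\ell\,\sigma_n(f)\notin W_n=W_{n+k}.$$
Thus $fC$ is mixed, and the gap is $\ell N-(n+k)=N-n$.

**Step 3.** *All relations have the same gap.*

Gaps are positive integers by Step 1. Let $f\equiv h$ be a relation with the least gap, and suppose that $\tilde f\equiv\tilde h$ has a larger gap. Apply Step 2 to the first with $\ell=\deg\tilde h$ and to the second with $\ell=\deg h$. The gaps do not change, so we may assume that $h$ and $\tilde h$ have the same leading form $z^M-w^M$.

Then $\deg\tilde f<\deg f$. So $f-\tilde f$ has the same leading form as $f$, and is mixed. On the other hand, $\deg(h-\tilde h)<M$. Therefore
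$$f-\tilde f\equiv h-\tilde h$$
is a relation with a smaller gap than $f\equiv h$, a contradiction.

**Step 4.** *Conclusion.*

Since $|S|\ge3$, the functions $1,s,s^2$ are linearly independent on $S$. Hence $s\notin W_2$, so $zw$ is mixed. The space $W_3$ contains $1$ and has dimension at most two, so it cannot contain both $s$ and $s^2$. Hence one of $z^2w$, $zw^2$ is mixed.

By hypothesis, these two mixed monomials, of degrees $2$ and $3$, are congruent to harmonic polynomials. By Step 3, those harmonic polynomials have consecutive degrees $N$ and $N+1$. By Step 1, $s^N=s^{N+1}=1$ for all $s\in S$. So $S=\{1\}$, contradicting $|S|\ge3$. ∎

## 3. Proof of Theorem 1

We use the standard fact that two coprime polynomials in $\mathbb C[x,y]$ have finitely many common zeros. (By Gauss's lemma they are coprime in $\mathbb C(x)[y]$, so the ideal they generate contains a nonzero polynomial in $x$ alone. The same holds for $y$.)

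*The boundary lies on a conic.* For some harmonic $h$, the nonzero polynomial $x^2+y^2-h$ vanishes on $\partial\Omega$. Let $q\in\mathbb C[x,y]$ be a nonzero polynomial of least degree vanishing on $\partial\Omega$. Replacing $q$ by its real or imaginary part, we may take it to be real.

We claim that $q$ divides every polynomial $g$ vanishing on $\partial\Omega$. Let $r=\gcd(g,q)$. A boundary point where $r\ne0$ is a common zero of the coprime polynomials $g/r$ and $q/r$, so there are only finitely many such points. Since $\partial\Omega$ has no isolated points, $r$ vanishes on all of $\partial\Omega$. By minimality $\deg r=\deg q$, which proves the claim.

The monomials $zw$, $z^2w$, $zw^2$ are linear combinations of the three given data. Each therefore agrees on $\partial\Omega$ with a harmonic polynomial, and by the claim is congruent to it modulo $q$. Theorem 2 gives $\deg q\le2$.

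*The conic is an ellipse with interior $\Omega$.* Let $p$ be any point of $\Omega$ with $q(p)\ne0$; such points exist because $\Omega$ is open and nonempty. Since $\Omega$ is bounded, every ray from $p$ meets $\partial\Omega$. So for each nonzero $v\in\mathbb R^2$ the polynomial
$$t\longmapsto q(p+tv)=q_2(v)\,t^2+(\nabla q(p)\cdot v)\,t+q(p)$$
has a positive and a negative root. Hence $q_2(v)\,q(p)<0$.

It follows that the quadratic form $q_2$ is definite, say positive, and that $q(p)<0$ for every such $p$. Thus $E=\{q<0\}$ is the interior of an ellipse, and $\Omega\subset\overline E$. As $\Omega$ is open, $\Omega\subset E$. Finally, $\partial\Omega\subset\{q=0\}$ does not meet the connected set $E$, so $\Omega=E$. ∎

## 4. Complements

### 4.1. Quadratic data do not suffice

The identity
$$(1+2x)\bigl((1-x)^2-3y^2\bigr)=1+2\operatorname{Re}z^3-3(x^2+y^2)$$
shows that $x^2+y^2$ agrees with a harmonic polynomial on the boundary of an equilateral triangle. So does every quadratic polynomial, being a constant multiple of $x^2+y^2$ plus a harmonic polynomial. The degree three in Theorem 1 is therefore optimal.

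### 4.2. Theorem 1 holds for every nonempty bounded open set

Drop the hypothesis on isolated points, and let $\Omega'\supset\Omega$ be the interior of $\overline\Omega$. Then $\partial\Omega'\subset\partial\Omega$.

Suppose that $p$ is an isolated point of $\partial\Omega'$. A small punctured disc about $p$ is connected, meets $\Omega'$ and misses $\partial\Omega'$, so it lies in $\Omega'$. The full disc then lies in $\overline\Omega$, which gives the contradiction $p\in\Omega'$.

Theorem 1 therefore applies to $\Omega'$. So $\Omega'=\{q<0\}$ is the interior of an ellipse, with $q$ quadratic. By the hypothesis on $x^2+y^2$, the polynomial $q$ agrees on $\partial\Omega$ with a harmonic polynomial. The latter vanishes on $\partial\Omega'$, so it is zero by the maximum principle. Thus $\partial\Omega\subset\{q=0\}$, and $\Omega=\Omega'$ by connectedness.

### 4.3. Tikaradze's conjecture in characteristic zero

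Tikaradze [7, Conjecture 1.2] conjectured the following statement for all fields. Shao and Zhan [6, Theorem 1.2] proved it over $\mathbb C$ for square-free divisors of $P(z)+Q(w)+czw$ with $\deg P=\deg Q\ge3$ and $c\ne0$.

**Theorem 3.** *Let $K$ be a field of characteristic zero, and let $q\in K[z,w]$ satisfy $K[z,w]=K[z]+K[w]+(q)$. Then $\deg q\le2$, or $q$ has degree at most one in $z$ or in $w$.*

**Proof.** Extending scalars, we may assume that $K$ is algebraically closed. Call the elements of $K[z]+K[w]$ harmonic. Suppose that $\deg q\ge3$ and $\deg_zq,\deg_wq\ge2$.

By hypothesis $q$ divides some $P(z)+Q(w)-zw$. So $a=\deg P$ and $b=\deg Q$ are at least $2$ and not both equal to $2$. In particular $a+b<ab$. By symmetry, assume $a\le b$.

Give $z$ weight $b$ and $w$ weight $a$. The weighted leading form $\hat q$ of $q$ divides a binomial $\alpha z^a+\beta w^b$ with $\alpha\beta\ne0$. It therefore contains a pure power of each variable, and their exponents must be $\deg_zq$ and $\deg_wq$. The polynomial $\hat q(1,s)$ divides $\alpha+\beta s^b$, so its roots are simple and nonzero. They form a set $S$ with
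$$|S|=\deg_wq=(b/a)\deg_zq\ge 2b/a.\tag{2}$$
Rescale $w$ so that $1\in S$.

If $a=b$, then $|S|=\deg q\ge3$, and Steps 1–4 of Section 2 apply unchanged.

Now let $a<b$, so that $|S|\ge3$ by (2). Use weighted degrees throughout the definitions of Section 2. The space $W_n$ is now spanned by $1$, included if $b\mid n$, and $s^{n/a}$, included if $a\mid n$.

In Step 1 we again get $N>n$ and $\sigma_N(h)=0$. A single monomial does not vanish at $(1,1)$, so $h_N$ is a nonzero multiple of $z^{N/b}-w^{N/a}$. Thus
$$a\mid N,\qquad b\mid N,\qquad s^{N/a}=1\ \text{ on }S.\tag{3}$$
In particular $\sigma_N(A)=\sigma_N(B)=1$ and $W_{n+N}=W_n$ for all $n\ge0$. These are the facts used in Steps 2 and 3, so all relations have the same gap.

The monomial $zw^j$ has weight $n=b+ja$, and $\sigma_n(zw^j)=s^j$. If $b\nmid ja$, then either $W_n=0$, or $a\mid b$ and $W_n$ is spanned by $s^{j+b/a}$. In the second case $s^{b/a}$ is not constant on $S$, by (2). So $zw^j$ is mixed whenever $b\nmid ja$.

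Since $b\nmid a$, this applies to $zw$ and to $zw^j$ for some $j\in\{2,3\}$. Their relations have equal gaps, so the harmonic sides have weights $N$ and $N+(j-1)a$ for some $N$. By (3), $s^{j-1}=1$ on $S$. Hence $|S|\le2$, a contradiction. ∎
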